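\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\mathbf k}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\ci}{\mathcal I}
\newcommand{\cp}{\mathcal P}
\newcommand{\ce}{\mathcal E}
\newcommand{\ca}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tD}{\tilde\Delta}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem*{thA}{Theorem 1.3}
\newtheorem*{thB}{Theorem 1.5}
\newtheorem*{prC}{Proposition 1.7}
\newtheorem*{lmD}{Lemma 1.9}
\newtheorem*{lmE}{Lemma 1.11}
\newtheorem*{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[Ampleness of automorphic line bundles]{On the ampleness of automorphic line bundles in characteristic $p$}
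\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 14C20, 20G25}

\begin{document}

\begin{abstract}
We determine which automorphic line bundles are nef, and which are ample, on the flag space of the special fiber of any Shimura variety of Hodge type at an odd prime of hyperspecial level. The case of Hilbert modular varieties is a conjecture of Tian and Xiao, proved by Yang.
\end{abstract}
\maketitle

\subsection*{1.1 Notations}
Throughout, $p$ is an odd prime and $\kk=\overline{\mathbb F}_p$. For a perfect $\kk$-algebra $R$, we write $\WW(R)$ for the ring of Witt vectors and $\sigma$ for its Frobenius.

Fix a Shimura datum of Hodge type and a sufficiently small level which is hyperspecial at $p$. Let $G$ be the corresponding reductive group over $\ZZ_p$. A symplectic embedding realizes $G$ as the stabilizer of a family of tensors on a $\ZZ_p$-lattice $V$, modelled on $H^1$ of the universal abelian scheme. Choose a maximal torus and a Borel subgroup $T\subset B$ over $\ZZ_p$. The Hodge filtration is given by a conjugacy class of cocharacters with weights $0$ and $1$ on $V$. Let $\mu\in X_*(T)$ be the member of this class for which the stabilizer $P$ of the weight $1$ subspace contains $B$.

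As in \cite{GK1}, the positive roots are those that do \emph{not} occur in $B$. Thus $\pair\gamma\mu\in\{0,-1\}$ for $\gamma>0$. Let $\Delta$ be the set of simple roots and $I=\{\beta\in\Delta;\pair\beta\mu=0\}$. For $\beta\in\Delta$, let $P_\beta\supset B$ be the associated minimal parabolic subgroup. The longest elements of the Weyl groups of $\Delta$ and $I$ are $w_0$ and $w_0^I$.

Let $G_i$ be the simple factors of the adjoint group of $G$ over $\WW(\kk)$. We write $\fg_i$, $\Phi_i$ and $\theta_i$ for the Lie algebra, the root system and the highest root of $G_i$. The Frobenius $\sigma$ acts on characters, on cocharacters and on the indices $i$. Call $i$ \emph{compact} if $\mu$ has trivial image in $G_i$, and in that case put $\nu_i=-\theta_i$. If $i$ is not compact, then $\Phi_i$ contains exactly one element of $\Delta-I$, which we call $\nu_i$. It has coefficient $1$ in $\theta_i$, and $w_0^I\nu_i=\theta_i$. Set
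\[\tD=\Delta\cup\{-\theta_i\}_i,\qquad w=w_0w_0^I,\qquad \phi=\sigma w.\]
The element $w$ permutes $\tD$ and acts trivially on the compact factors. For every $i$ we have $\phi(\nu_i)=-\theta_{\sigma i}$. If $i$ is not compact, then $\phi(-\theta_i)\in\Delta$.

\subsection*{1.2}
Let $S^\circ$ be the fiber over $\kk$ of the integral canonical model \cite{Ki1}, and let $S$ be a smooth projective toroidal compactification of it \cite{MP}. The trivializations of the (logarithmic) de Rham cohomology that respect the tensors and the Hodge filtration form a $P$-torsor $\cp\to S$. The \emph{flag space} is $Y=\cp/B$. It is smooth and projective of dimension $\dim G/B$. We write $Y^\circ$ for the part over $S^\circ$.

Each $\lambda\in X^*(T)$ gives an \emph{automorphic line bundle} $\cl(\lambda)=\cp\times^B\kk_\lambda$ on $Y$. Its sections are the mod $p$ automorphic forms of weight $\lambda$. The Hodge line bundle $\omega$ on $S$ comes from an ample line bundle on the minimal compactification, and its pullback to $Y$ is $\cl(\eta)$ for a character $\eta$ of $P$.

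We consider the problem of deciding which $\cl(\lambda)$ are ample (see the introduction of \cite{GK1}). To state the answer, we attach a rational cocharacter $c_\beta$ to each $\beta\in\Delta$.

For $\beta\in I$, set $c_\beta=\beta^\vee$. For $\alpha=\nu_i\in\Delta-I$, let $r=r(\alpha)$ be the least positive integer such that $\sigma^ri$ is not compact. Then $\phi^j\alpha=-\theta_{\sigma^ji}$ for $1\le j\le r$, and $\phi^{r+1}\alpha\in\Delta$. If $\alpha$ is orthogonal to $\phi^r\alpha$, set
\[c_\alpha=\sum_{0\le j\le r}p^j\phi^j\alpha^\vee=\alpha^\vee-\sum_{j=1}^rp^j\theta^\vee_{\sigma^ji}.\]
Otherwise we call $\alpha$ \emph{exceptional}. This happens exactly when $i$ is the only noncompact index in its $\sigma$-orbit, $G_i$ is of type $A$, and $\alpha$ is an end node. In this case let $N$ be the size of the $\phi$-orbit of $\alpha$ and set
\[c_\alpha=\sum_{r-N<j\le r}p^j\phi^j\alpha^\vee.\]

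\begin{thA}
Let $\lambda\in X^*(T)$.

(1) $\cl(\lambda)$ is nef on $Y$ if and only if $\pair\lambda{c_\beta}\ge0$ for all $\beta\in\Delta$.

(2) If $S^\circ$ is proper, then $\cl(\lambda)$ is ample on $Y$ if and only if $\pair\lambda{c_\beta}>0$ for all $\beta\in\Delta$. In general, let $D$ be an effective divisor supported on $S-S^\circ$ such that $\omega^m(-D)$ is ample for some $m$. Then these strict inequalities hold if and only if $\cl(n\lambda)(-D)$ is ample for $n\gg0$.

(3) If $S^\circ$ is proper and $\lambda$ is a character of $P$, then the line bundle on $S$ attached to $\lambda$ is ample if and only if $\pair\lambda{c_\alpha}>0$ for all $\alpha\in\Delta-I$.
\end{thA}

For example, on the flag space of a Siegel variety of any genus $g$, the line bundle of classical weight $(k_1,\dots,k_g)$ is nef if and only if $pk_g\ge k_1\ge\cdots\ge k_g$. Other types are listed in 1.16.

\begin{rmk}
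Hilbert modular surfaces were treated by Andreatta and Goren \cite{AG}. For Hilbert and quaternionic Shimura varieties, Tian and Xiao \cite{TX} proved the necessity of the inequalities in (3) and conjectured their sufficiency. Yang proved this conjecture in \cite{Y1} and found a criterion for flag spaces of unitary Shimura varieties in \cite{Y2}, through a detailed description of strata. For other groups, including $\mathrm{GSp}_{2g}$ for general $g$, the results known to us are the sufficient conditions of Brunebarbe, Goldring, Koskivirta and Stroh \cite{BGKS} and of Alexandre \cite{Al}, who applies them to vanishing theorems.

Our proof of nefness uses no stratification. It resembles the way in which Deligne and Lusztig \cite[9.7]{DL} and He \cite{He} obtain positivity from linear inequalities where the Frobenius outweighs the Weyl group. We return to this in 1.15.
\end{rmk}

We begin by recalling what is needed about the crystal on $S$.

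\subsection*{1.4}
Let $R$ be a perfect $\kk$-algebra and let $\ci(R)$ be the preimage of $B(R)$ in $G(\WW(R))$. It is generated by $T(\WW(R))$ and the root subgroups $u_{-\gamma}(\WW(R))$, $u_\gamma(p\WW(R))$ for $\gamma>0$. Choose a representative $\dot w\in G(\WW(\kk))$ of $w$ and set
\[\tau=\dot w\mu(p),\qquad \Theta(y)=\sigma(\tau y\tau^{-1})\quad\text{for }y\in G(\WW(R)[1/p]).\]
Then $\Theta$ maps $u_\gamma(p^n\WW(R))$ onto $u_{\phi\gamma}(p^{n+\pair\gamma\mu}\WW(R))$. The element $w$ changes the sign of $\gamma$ exactly when $\pair\gamma\mu\ne0$. Hence $\Theta$ preserves $\ci(R)$.

Put $\epsilon_\beta=0$ for $\beta\in\Delta$ and $\epsilon_\beta=1$ for $\beta\in\tD-\Delta$. Let $H_\beta(R)$ be the group generated by $u_\beta(p^{-\epsilon_\beta}\WW(R))$ and $u_{-\beta}(p^{\epsilon_\beta}\WW(R))$. It lies in $G(\WW(R))$ if $\beta\in\Delta$. Since $\epsilon_{\phi\beta}=\epsilon_\beta-\pair\beta\mu$, we have $\Theta(H_\beta(R))=H_{\phi\beta}(R)$.

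Evaluating the logarithmic Dieudonn\'e crystal on the Witt vectors of the perfection of $S$ gives a locally free $\WW(\co)$-module $M$, with tensors and with a $\sigma$-linear Frobenius $F$. A \emph{frame} over a morphism $\operatorname{Spec}R\to Y$ is a tensor preserving isomorphism $V\otimes\WW(R)\to M_R$ whose reduction modulo $p$ is a section of the $B$-torsor $\cp\to Y$.

The next theorem collects known results. It is the only place where $p\ne2$ is used.

\begin{thB}
(1) Frames exist Zariski locally, and any two differ by an element of $\ci(R)$. In a frame, $F=g\circ\sigma\circ\tau$ with $g\in G(\WW(R))$.

(2) Let $\bar g$ be the reduction of $g$ modulo $p$, and let $\beta\in\Delta$. The locus in $Y^\circ$ where $\bar g\in P_\beta$ is nonempty of pure dimension $1$.

(3) Let $X=\{u\ci;\ u^{-1}\Theta(u)\in G(\WW)\}$, a closed subspace of the Witt vector affine flag variety. There is a morphism $X\to Y^\circ$ under which $\cp\to Y$ pulls back to the tautological $B$-torsor.
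\end{thB}

We explain how to read these statements from the literature.

Over $S^\circ$, part (1) says that the crystalline tensors are fixed by $F$ and define a $G$-torsor, and that the Hodge filtration is the kernel of $F$ modulo $p$. See \cite[1.5]{Ki1} and \cite[7.2]{XZ}. The crystal, the tensors and the torsors extend to $S$ by \cite[1.3 and 4.3]{MP}; see also \cite[Theorem A]{In}. The matrix $g$ remains integral along the boundary, because $\WW(R)[1/p]\cap\WW(R')=\WW(R)$ for any inclusion $R\subset R'$ of perfect rings.

The element $\bar g$ defines the morphism $Y^\circ\to[B\backslash G/B]$ of \cite[1.2.3]{GK2}. It is smooth, since the map from $S^\circ$ to the stack of $G$-zips is smooth \cite{Zh}. This gives the dimension in (2). The locus is nonempty because it contains the image of the base point of $X$.

For (3), the element $\sigma(\tau)$ normalizes an Iwahori subgroup and so is basic. The basic locus is nonempty by \cite{KMS}. Rapoport--Zink uniformization (\cite[1.4.4]{Ki2}, \cite[7.2]{XZ}) then gives a morphism $X\to S^\circ$ along which $(M,F)$, with its tensors, pulls back to $(u(V\otimes\WW(\co)),\sigma\circ\tau)$. In the basis $u$ we have $F=u^{-1}\Theta(u)\circ\sigma\circ\tau$. So $u$ respects the Hodge filtration and lifts this morphism to $Y^\circ$.

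\subsection*{1.6}
By a \emph{curve} in $Y$ we mean a nonconstant morphism $C\to Y$, where $C$ is the perfection of a smooth connected projective curve over $\kk$. Such morphisms, and vector bundles on $C$, descend to models of finite type. So nefness can be tested on curves in this sense, and vector bundles on $C$ have degrees in $\ZZ[1/p]$. Pullback by the Frobenius multiplies degrees by $p$.

The \emph{degree} of a $B$-torsor on $C$ is the element $d\in X_*(T)\otimes\QQ$ such that the line bundle attached to any $\lambda$ has degree $\pair\lambda d$. The degree of a curve in $Y$ is that of the pullback of $\cp$. Since $\Theta$ acts on the quotient $T$ of $\ci$ by $t\mapsto\sigma(wtw^{-1})$, we have:

(a) If a cocycle with values in $\ci$ defines a $B$-torsor of degree $d$, then its image under $\Theta$ defines one of degree $p\phi(d)$.

Changing a frame by $y\in\ci(R)$ replaces $g$ by $y^{-1}g\Theta(y)$. Suppose that, along a curve of degree $d$, the element $\bar g$ lies in a parabolic subgroup $P'\supset B$. For a character $\chi$ of $P'$, the units $\chi(\bar g)$ identify the line bundles with cocycles $\chi(y)$ and $\chi(\Theta y)$. So by (a):

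(b) $\pair\chi{(p\phi-1)d}=0$ for all characters $\chi$ of $P'$.

As $\phi$ has finite order, $p\phi-1$ is invertible. It preserves the $\QQ$-span $E$ of the coroots. Taking $P'=G$ in (b), we see that the degree of every curve lies in $E$.

Theorem 1.3 will be deduced from the following description of the cone of curves.

\begin{prC}
(1) The $c_\beta$, $\beta\in\Delta$, form a basis of $E$. The degree of any curve in $Y$ has nonnegative coordinates in this basis.

(2) For each $\beta\in\Delta$, there is a curve in $Y$ which meets $Y^\circ$ and whose degree is a positive multiple of $c_\beta$.
\end{prC}

Assume the proposition. Theorem 1.3 (1) is immediate.

For (2), choose $\rho\in X^*(T)$ with $\pair\rho{\beta^\vee}>0$ for $\beta\in I$. Then $\cl(\rho)$ is ample relative to $S$, so $\cl(\varepsilon\rho+m\eta)(-D)$ is an ample $\QQ$-line bundle for small rational $\varepsilon>0$. If $\lambda$ satisfies the strict inequalities, then $\cl(n\lambda-\varepsilon\rho-m\eta)$ is nef for $n\gg0$. Hence $\cl(n\lambda)(-D)$ is ample. The converse holds because $D$ has nonnegative degree on the curves of Proposition 1.7 (2). If $S^\circ$ is proper, we take $D=0$.

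For (3), the inequalities imply that $\cl(n\lambda-\eta)$ is nef for $n\gg0$, and $\omega$ is ample. Conversely, a curve in a fiber of $Y\to S$ has degree in the span of the $c_\beta$ with $\beta\in I$. So the curve attached to $\alpha\notin I$ is not contracted in $S$, and an ample line bundle on $S$ has positive degree on it.

\subsection*{1.8 Reduction to a system of inequalities}
For $\beta\in\Delta\cap\Phi_i$, let $\varpi_\beta$ be the fundamental weight and $m_\beta=\pair{\varpi_\beta}{\theta_i^\vee}$. For $\beta=-\theta_i$, put $\varpi_\beta=0$ and $m_\beta=1$. Note that $m_{\nu_i}=1$ for all $i$.

Every $d\in E$ can be written uniquely as
\[d=\sum_{\beta\in\tD}h_\beta\beta^\vee,\qquad\text{with }h_{\phi\nu_i}=p\,h_{\nu_i}\text{ for all }i.\]
Indeed, the solutions of the first equation are
\[h_\beta=\pair{\varpi_\beta}d+m_\beta t_i\qquad(\beta\in\tD\cap\Phi_i),\]
with arbitrary $t_i\in\QQ$. The other equations read $t_{\sigma i}-pt_i=p\pair{\varpi_{\nu_i}}d$. They have a unique solution, since $\sigma$ is a permutation and $p>1$.

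The set $\tD-I$ is the disjoint union of the strings $\{\phi^j\alpha;\ 0\le j\le r(\alpha)\}$ for $\alpha\in\Delta-I$, and of the roots $-\theta_i$ for which the whole $\sigma$-orbit of $i$ is compact. On a string we have $h_{\phi^j\alpha}=p^jh_\alpha$. For the roots of the second kind, $t_{\sigma i}=pt_i$ along the orbit, so $h_{-\theta_i}=t_i=0$. If $\alpha$ is exceptional, the roots $\phi^j\alpha$ with $r-N<j<0$ are distinct elements of $I$. Therefore
\[d=\sum_{\alpha\in\Delta-I}h_\alpha c_\alpha+\sum_{\beta\in I}h'_\beta c_\beta,\]
where $h'_\beta=h_\beta-p^jh_\alpha$ if $\beta=\phi^j\alpha$ with $\alpha$ exceptional and $r-N<j<0$, and $h'_\beta=h_\beta$ otherwise.

In particular the $c_\beta$ span $E$, so they form a basis. Proposition 1.7 (1) now comes down to the following lemma.

\begin{lmD}
Let $d$ be the degree of a curve in $Y$. Then

(1) $h_\beta\ge0$ for all $\beta\in\tD$.

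(2) If $\alpha$ is exceptional and $r-N<j<0$, then $h_{\phi^j\alpha}\ge p^jh_\alpha$.
\end{lmD}

\subsection*{1.10 Lattices on a curve}
Let $C$ be as in 1.6, with function field $K$. Let $\Lambda_0$ be a locally free $\WW(\co_C)$-module of finite rank. A \emph{lattice} in $\Lambda_0[1/p]$ is a locally free $\WW(\co_C)$-submodule $\Lambda$ of finite rank with $\Lambda[1/p]=\Lambda_0[1/p]$. We write $\Lambda_K$ for its base change to $\WW(K)$.

A local section of $\Lambda_0[1/p]$ lies in $\Lambda$ if and only if it lies in $\Lambda_K$, since $\WW(R)[1/p]\cap\WW(K)=\WW(R)$ for each nonempty affine open $\operatorname{Spec}R$. Any subspace of $\Lambda_K/p\Lambda_K$ extends to a subbundle of $\Lambda/p\Lambda$. The preimage of this subbundle in $\Lambda$ is a lattice, as one sees by lifting an adapted local basis. Repeating this step, we find that $\Lambda\mapsto\Lambda_K$ is an isomorphism of partially ordered sets from the lattices onto the $\WW(K)$-lattices in $(\Lambda_0)_K[1/p]$. We also find that $\Lambda/\Lambda'$ is a vector bundle whenever $p\Lambda\subset\Lambda'\subset\Lambda$.

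For lattices $\Lambda'\subset\Lambda$, choose a chain of lattices $\Lambda=\Lambda^0\supset\cdots\supset\Lambda^n=\Lambda'$ with $p\Lambda^j\subset\Lambda^{j+1}$, and set
\[[\Lambda:\Lambda']=\sum_j\deg(\Lambda^j/\Lambda^{j+1}).\]
This does not depend on the chain. Indeed, refinement does not change the sum, so it is enough to compare two maximal chains. We use induction on their length. If their first steps agree, we are done. Otherwise the intersection $\Lambda''$ of the first steps contains $p\Lambda$ and $\Lambda'$, and by induction both sums equal $\deg(\Lambda/\Lambda'')+[\Lambda'':\Lambda']$.

The symbol extends uniquely to all pairs of lattices so that $[\Lambda:\Lambda']+[\Lambda':\Lambda'']=[\Lambda:\Lambda'']$. It is the degree of the determinant line bundle of Bhatt and Scholze \cite{BS}.

\begin{lmE}
For each lattice $\Lambda$ there is a constant $c\ge0$ such that $[\Lambda:\Lambda']\ge-cn$ for all $n\ge0$ and all lattices $\Lambda'$ with $p^n\Lambda\subset\Lambda'\subset\Lambda$.
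\end{lmE}

\begin{proof}
Choose a line bundle $\mathcal H$ of nonnegative degree such that $(\Lambda/p\Lambda)\otimes\mathcal H$ is globally generated. Let $\Lambda^j$ be the lattice with $\Lambda^j_K=\Lambda'_K+p^j\Lambda_K$. Multiplication by $p^j$ induces a generically surjective map $\Lambda/p\Lambda\to\Lambda^j/\Lambda^{j+1}$. So the determinant of $(\Lambda^j/\Lambda^{j+1})\otimes\mathcal H$ has a nonzero section. Hence $\deg(\Lambda^j/\Lambda^{j+1})\ge-c$ with $c=\operatorname{rank}\Lambda\cdot\deg\mathcal H$. Now sum over $0\le j<n$.
\end{proof}

\subsection*{1.12 Reduction to the heights of lattices}
We prove Lemma 1.9 (1). Fix a curve $C\to Y$ of degree $d$. Twisting $\fg_i\otimes\WW(\co_C)$ by the transition matrices of the frames gives a locally free module $M_i$. The formula $\Ad(g)\circ\sigma\circ\Ad(\tau)$ defines $\sigma$-linear bijections
\[F:M_i[1/p]\to M_{\sigma i}[1/p].\]
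They take lattices to lattices, and $[F\Lambda:F\Lambda']=p[\Lambda:\Lambda']$. The bundle $M_i/pM_i$ has degree $\sum_{\gamma\in\Phi_i}\pair\gamma d=0$. Since $[pM_i:p\Lambda]=[M_i:\Lambda]$, it follows that $[\Lambda:p\Lambda]=0$ for all $\Lambda$.

Let $\kappa_i(x,x')=\sum_{\gamma\in\Phi_i}\pair\gamma x\pair\gamma{x'}$ and $e_i=\frac12\kappa_i(\theta_i^\vee,\theta_i^\vee)$. Then $e_{\sigma i}=e_i>0$. With $t_i$ as in 1.8, define the \emph{height} of a lattice $\Lambda\subset M_i[1/p]$ by
\[\hgt(\Lambda)=t_i+[M_i:\Lambda]/e_i.\]

{\it Step 1}. We express $h_\beta$ as an average of heights. Consider the alcove of real coweights $x$ of $G_i$ with $0\le\pair\gamma x\le1$ for all positive $\gamma\in\Phi_i$. Its vertices $x_\beta$ are indexed by $\beta\in\tD\cap\Phi_i$. Here $x_{-\theta_i}=0$, and for simple $\beta$ the vertex $x_\beta$ is the multiple of the fundamental coweight with $\pair{\theta_i}{x_\beta}=1$.

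For $x$ in the alcove and $s\in\mathbb R$, consider in each frame the Moy--Prasad lattice
\[\Lambda(x,s)=\bigoplus_{\gamma\in\Phi_i\cup\{0\}}p^{\lceil s+\pair\gamma x\rceil}\fg_{i,\gamma}\otimes\WW(\co_C),\]
where $\fg_{i,\gamma}$ is the weight space. The operator $\Ad(u_{\gamma'}(z))$ maps $\fg_{i,\gamma}$ into $\sum_{j\ge0}z^j\fg_{i,\gamma+j\gamma'}$. So $\Lambda(x,s)$ is stable under the generators of $\ci$ given in 1.4, and it defines a lattice on all of $C$.

Take $x_0$ in the interior of the alcove. On the graded pieces of the filtration $\Lambda(x_0,\cdot)$, the group $\ci$ acts through $T$. If $\Lambda'\subset\Lambda$ are two lattices of the form $\Lambda(x,s)$, then the lattices $\Lambda'+(\Lambda\cap\Lambda(x_0,\cdot))$ form a chain between them. Its quotients are direct sums of bundles $\cl(\gamma)$, with $\cl(\gamma)\otimes\fg_{i,\gamma}$ occurring once for each $n$ such that $p^n\fg_{i,\gamma}$ lies in $\Lambda$ but not in $\Lambda'$. Comparing both $M_i$ and $\Lambda(x,s)$ with $p^nM_i$ for large $n$, we get
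\[[M_i:\Lambda(x,s)]=\sum_{\gamma\in\Phi_i}\lceil s+\pair\gamma x\rceil\pair\gamma d.\]
Since $\int_{-1}^0\lceil s+a\rceil\,ds=a$ for all real $a$, the average of this over $-1<s\le0$ is $\kappa_i(x,d)$.

By invariance under the Weyl group, $\kappa_i(x,\gamma^\vee)=\frac12\kappa_i(\gamma^\vee,\gamma^\vee)\pair\gamma x$. So for simple $\beta$, the form $\kappa_i(x_\beta,\cdot)$ vanishes on the simple coroots other than $\beta^\vee$ and takes the value $e_i$ on $\theta_i^\vee$. Thus $\kappa_i(x_\beta,\cdot)=e_i\varpi_\beta/m_\beta$. This also holds for $\beta=-\theta_i$. We obtain
\[\tag{a}\int_{-1}^0\hgt(\Lambda(x_\beta,s))\,ds=t_i+\frac{\pair{\varpi_\beta}d}{m_\beta}=\frac{h_\beta}{m_\beta}.\]
If all roots take integral values on $x_\beta$, then the integrand is constant, equal to $\hgt(\Lambda(x_\beta,0))$.

{\it Step 2}. We show that $\hgt(F\Lambda)=p\hgt(\Lambda)$. The image of $\mu$ in $G_i$ is $-x_{\nu_i}$. Hence
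\[F^{-1}M_{\sigma i}=\Ad(\mu(p))^{-1}M_i=\Lambda(x_{\nu_i},0).\]
By (a), this lattice has height $h_{\nu_i}=t_{\sigma i}/p$. So
\[\hgt(F\Lambda)=t_{\sigma i}+p\,[F^{-1}M_{\sigma i}:\Lambda]/e_i=t_{\sigma i}+p\bigl(\hgt(\Lambda)-t_{\sigma i}/p\bigr)=p\hgt(\Lambda).\]

{\it Step 3}. We show that every lattice $\Lambda\subset M_i[1/p]$ has nonnegative height. Choose $m\ge1$ with $\sigma^mi=i$, and $b\ge0$ with $p^b\Lambda\subset F^m\Lambda\subset p^{-b}\Lambda$. For every $n\ge1$,
\[p^{2bn}\Lambda\subset p^{bn}F^{mn}\Lambda\subset\Lambda.\]
Multiplication by $p$ does not change heights. So Step 2 and Lemma 1.11 give
\[\tag{*}(p^{mn}-1)\,e_i\hgt(\Lambda)=[\Lambda:p^{bn}F^{mn}\Lambda]\ge-2bcn.\]
Letting $n\to\infty$, we get $\hgt(\Lambda)\ge0$. By (a), this proves Lemma 1.9 (1).

\subsection*{1.13 The exceptional roots}
We prove Lemma 1.9 (2). Let $\alpha=\nu_i$ be exceptional and $q=p^r$. Identify $G_i$ with $\PGL_n$ so that $B$ is lower triangular, the simple roots are $\alpha_1,\dots,\alpha_{n-1}$, and $\alpha=\alpha_1$. Put $\alpha_0=-\theta_i$.

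The map $\phi^r$ is a symmetry of the cycle $(\alpha_l)_{l\in\ZZ/n}$ that takes $\alpha_1$ to $\alpha_0$. If $\sigma^r$ acts trivially on the Dynkin diagram of $G_i$, it is a rotation and $N=nr$. Otherwise it is a reflection and $N=2r$. In both cases $\phi^{r-lr}\alpha=\alpha_l$ for $0\le l<N/r$.

Fix a frame at the generic point of $C$. A vertex of the building of $G_i$ over $\WW(K)[1/p]$ is the homothety class of a lattice $A\subset\WW(K)[1/p]^n$. By 1.10, the Lie algebra of $\PGL(A)$ defines a lattice in $M_i[1/p]$. We write $\hgt(A)$ for its height. The same applies to each factor $G_{\sigma^ji}$. The map $F$ comes from semilinear isomorphisms between these groups. So it takes vertices to vertices, and it multiplies their heights by $p$.

Let $A_0=\WW(K)^n$ and $A_1=\operatorname{diag}(p,1,\dots,1)A_0$. The indices $\sigma i,\dots,\sigma^{r-1}i$ are compact, so $F^{-r}M_i=F^{-1}M_{\sigma i}=\Lambda(x_\alpha,0)$. Thus $F^r$ takes the class of $A_1$ to that of $A_0$, and
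\[\hgt(A_0)=t_i,\qquad\hgt(A_1)=h_\alpha=t_i/q.\]

Let $\ce$ be a vector bundle of rank $n$ on $C$ which induces the given $G_i$-torsor. A lattice $A$ with $pA_0\subset A\subset A_0$ corresponds to a subbundle $\ca\subset\ce$. The first equality in 1.12 (a) was derived using only that the transition matrices lie in $\ci$. So it holds for the lattices attached to any $B$-reduction of the $G$-torsor on $C$, with $d$ replaced by the degree of that reduction and with the same $t_i$. Applying it to a full flag of $\ce$ through $\ca$, we get
\[\tag{a}\hgt(A)=t_i-\deg\ca+\frac{\operatorname{rank}\ca}n\deg\ce.\]

\begin{clm}
If $pA_0\subset A\subset A_0$ and $A_0/A$ has length $l<N/r$, then $\hgt(A)\ge q^{-l}t_i$.
\end{clm}

We use induction on $l$. There is nothing to prove for $A=A_0$ or $A=A_1$.

Suppose that $l\ge1$ and $A\not\subset A_1$. Then $(\ca\oplus\ca_1)/(\ca\cap\ca_1)\to\ce$ is generically an isomorphism, so $\deg\ca+\deg\ca_1\le\deg\ce+\deg(\ca\cap\ca_1)$. By (a),
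\[\hgt(A)+\hgt(A_1)\ge\hgt(A_0)+\hgt(A\cap A_1).\]
All heights are nonnegative. Hence $\hgt(A)\ge(1-q^{-1})t_i\ge q^{-l}t_i$.

Suppose that $A\subsetneq A_1$. Then $l\ge2$, so $N>2r$ and $\sigma^r$ acts trivially on the Dynkin diagram. Thus $F^r$ is induced by a $\sigma^r$-linear bijection $f$ of $\WW(K)[1/p]^n$, which we normalize by $fA_1=A_0$. The lattice $fA$ has colength $l-1$ in $A_0$ and contains $f(pA_1)=pA_0$. By induction, $\hgt(A)=q^{-1}\hgt(fA)\ge q^{-l}t_i$. The claim is proved.

Now let $r-N<j<0$ and $\beta=\phi^j\alpha$. Write $j=j'-lr$ with $1\le j'\le r$, so that $1\le l<N/r$. The lattice $\Lambda(x_\beta,0)$ has height $h_\beta$. It corresponds to a neighbor of type $\beta$ of the base vertex in the building of $G_{\sigma^{j'}i}$. On the compact factors, $F$ is the composition of $\sigma$ with an element of $G(\WW(K))$. Hence $F^{r-j'}$ takes this vertex to a neighbor of $A_0$ of type $\phi^{r-j'}\beta=\alpha_l$, that is, to a lattice $A$ of colength $l$ as in the claim. Therefore
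\[p^{r-j'}h_\beta\ge q^{-l}t_i=q^{1-l}h_\alpha,\]
which says that $h_\beta\ge p^jh_\alpha$. This proves Lemma 1.9, and with it Proposition 1.7 (1).

\subsection*{1.14 The extremal curves}
It remains to prove Proposition 1.7 (2).

Case 1. $\beta\in I$. The line $P_\beta/B$ in a fiber of $Y^\circ\to S^\circ$ has degree $\beta^\vee=c_\beta$.

Case 2. $\alpha\in\Delta-I$ is not exceptional. Any two of the roots $\alpha,\phi\alpha,\dots,\phi^r\alpha$ either lie in different factors or are orthogonal long roots. So the groups $H_{\phi^j\alpha}(R)$, $0\le j\le r$, commute with one another.

Let $C$ be the perfection of $P_\alpha/B\cong\mathbb P^1$. Over each of the two standard affine charts $\operatorname{Spec}R$, lift the tautological point to an element $z\in H_\alpha(R)$, and set
\[u=z\,\Theta(z)\cdots\Theta^r(z).\]
The factors commute, so $u^{-1}\Theta(u)=z^{-1}\Theta^{r+1}(z)$. This lies in $G(\WW(R))$, since $\alpha$ and $\phi^{r+1}\alpha$ belong to $\Delta$.

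On the overlap of the charts, the two lifts $z$ differ by some $y\in H_\alpha\cap\ci$, which defines a $B$-torsor of degree $\alpha^\vee$. The two elements $u$ then differ by $y\,\Theta(y)\cdots\Theta^r(y)\in\ci$. So we have a morphism $C\to X$. By Theorem 1.5 (3) and 1.6 (a), its composition with $X\to Y^\circ$ has degree $\sum_{j=0}^rp^j\phi^j\alpha^\vee=c_\alpha$. It is nonconstant because $c_\alpha\ne0$.

Case 3. $\alpha$ is exceptional. Let $\beta=\phi^{r+1}\alpha\in\Delta$. By Theorem 1.5 (2), there is a curve $C\to Y$ which meets $Y^\circ$ and along which $\bar g\in P_\beta$. Let $d$ be its degree. By 1.6 (b), $(p\phi-1)d\in\QQ\beta^\vee$. On the other hand,
\[(p\phi-1)c_\alpha=(p^{r+1}-p^{r+1-N})\beta^\vee.\]
So $d=tc_\alpha$ for some $t\in\QQ$, and $t\ge0$ by Proposition 1.7 (1). If $C$ lies in a fiber of $Y\to S$, then a relatively ample $\cl(\rho)$ has positive degree on it. Otherwise $\omega$ has positive degree on it, since $C$ meets $Y^\circ$. Thus $d\ne0$ and $t>0$.

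This completes the proof of Proposition 1.7 and of Theorem 1.3.

\subsection*{1.15}
We now compare the argument with earlier ones. In \cite{He}, the affineness of a Deligne--Lusztig variety is reduced, through \cite[9.7]{DL}, to linear inequalities among the coordinates of a coweight. In each of them a term multiplied by $q$ must outweigh a term coming from the Weyl group. For small $q$ this is achieved by a careful choice of the Weyl group element within its cyclic shift class.

Inequality $(*)$ in 1.12 is the same comparison for the affine Weyl group. There the relative position of $\Lambda$ and $F^{mn}\Lambda$ contributes a term which is at worst linear in $n$, while the Frobenius contributes $p^{mn}$. This is why no lower bound on $p$ in terms of $G$ appears. The cocharacters $c_\alpha$ are geometric progressions along Frobenius orbits, like the coweights in \cite[1.12]{He}.

Powers of the Frobenius were used in a related way by Bonnaf\'e and Rouquier \cite{BR}. Following a numerical invariant along elementary modifications of a lattice, as in 1.10, goes back to Langton \cite{La}. For the Siegel threefold, the curve in Case 2 of 1.14 is the pencil of Moret-Bailly \cite{MB}.

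\subsection*{1.16}
We end by writing out the inequality $\pair\lambda{c_\alpha}>0$ for $\alpha\in\Delta-I$. We use Bourbaki's labelling and coordinates, and write $\lambda=(\lambda_1,\lambda_2,\dots)$. Except in the last entry, the adjoint group is absolutely simple. The criterion in Theorem 1.3 (2) consists of the inequality below together with $\pair\lambda{\beta^\vee}>0$ for $\beta\in I$.

\medskip
{\bf Type $A_{n-1}$}

Case 1. $\alpha=\alpha_s$ with $2\le s\le n-2$. The inequality is $\lambda_s-\lambda_{s+1}>p(\lambda_1-\lambda_n)$.

Case 2. $\alpha=\alpha_1$. The inequality is $\sum_{l=1}^{n-1}p^{1-l}(\lambda_l-\lambda_{l+1})>p(\lambda_1-\lambda_n)$. The case $\alpha=\alpha_{n-1}$ is symmetric.

\medskip
{\bf Type ${}^2A_{n-1}$}

For every $\alpha=\alpha_s$, the inequality is $\lambda_s-\lambda_{s+1}>p(\lambda_1-\lambda_n)$.

\medskip
{\bf Type $B_n$}

Here $\alpha=\alpha_1$, and the inequality is $\lambda_1-\lambda_2>p(\lambda_1+\lambda_2)$.

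\medskip
{\bf Type $C_n$}

Here $\alpha=\alpha_n$, and the inequality is $\lambda_n>p\lambda_1$. In terms of the classical weights $k_j=-\lambda_{n+1-j}$, it reads $pk_n>k_1$.

\medskip
{\bf Type $D_n$ and ${}^2D_n$}

Case 1. $\alpha=\alpha_1$. The inequality is $\lambda_1-\lambda_2>p(\lambda_1+\lambda_2)$.

Case 2. $\alpha=\alpha_n$. The inequality is $\lambda_{n-1}+\lambda_n>p(\lambda_1+\lambda_2)$. For $\alpha=\alpha_{n-1}$, change the sign of $\lambda_n$.

\medskip
{\bf Hilbert modular varieties}

Here $I=\emptyset$ and $Y=S$. With $k_i=-\pair\lambda{\nu_i^\vee}$, the inequalities are $pk_{\sigma i}>k_i$ for all $i$, as in \cite{TX} and \cite{Y1}.

\end{document}
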